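\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{basic}{Basic Lemma}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\bbg{\mathbb{G}}
\def\Fp{\mathbb{F}_p}
\def\W{\mathcal{W}}
\def\G{\mathcal{G}}
\def\la{\lambda}
\def\om{\omega}
\def\SL{\mathrm{SL}}

\begin{document}

\title[Joinings of sparse unipotent groups]{A joining classification for doubly exponentially sparse unipotent groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the ergodic joinings of a unipotent group acting on two finite volume quotients of simple groups over a local field of positive characteristic. The characteristic and the lattices are arbitrary, and the acting group need not be algebraic. It suffices that it contain elements $u(t_n)$ of a one-parameter group with $t_n\to\infty$ and $|t_{n+1}|\le|t_n|^{1+\delta}$, for a small constant $\delta>0$. This is sharp up to the value of $\delta$.
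\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statements of the main results}

Let $k$ be a local field of characteristic $p>0$. For $i=1,2$ let $\bbg_i$ be a connected, simply connected, absolutely almost simple, isotropic $k$-group, let $\Gamma_i$ be any lattice in $G_i=\bbg_i(k)$, and let $m_i$ be the Haar probability measure on $X_i=G_i/\Gamma_i$. A \emph{joining} is a probability measure on $X=X_1\times X_2$ with marginals $m_1$ and $m_2$. One example is $m=m_1\times m_2$. For another, let $\tau:G_1\to G_2$ be given by an automorphism of the field $k$ followed by a $k$-isomorphism of algebraic groups. An invariant probability measure $m_\tau$ on a closed orbit of $\Delta_\tau=\{(g,\tau(g)):g\in G_1\}$ is called a \emph{graph joining}.

Fix nontrivial $k$-homomorphisms $u_i:\bbg_a\to\bbg_i$. To an additive subgroup $\Lambda\subset k$ we associate the group
$$V=\{v(t):t\in\Lambda\},\qquad v(t)=(u_1(t),u_2(t)).$$

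\begin{thm}\label{joining}
There is $\delta>0$, depending only on $X_2$ and $u_2$, with the following property. Suppose that
\begin{equation}\label{gap}
\text{for all large $R$ there is $t\in\Lambda$ with }R\le|t|\le R^{1+\delta}.
\end{equation}
Let $F\subset G_1\times G_2$ be any group of unipotent elements containing $V$, and let $\mu$ be an $F$-invariant ergodic joining. Then either
\begin{itemize}
\item[(i)] $\mu=m$, or
\item[(ii)] there is a graph joining $m_\tau$ such that $\{f_2\tau(f_1)^{-1}:(f_1,f_2)\in F\}$ has compact closure $\mathcal C$, and
$$\mu=\int_{\mathcal C}(1,h)m_\tau\,d\rho(h).$$
Here $\rho$ is the unique probability measure on $\mathcal C$ invariant under the maps $h\mapsto f_2h\tau(f_1)^{-1}$.
\end{itemize}
If $F$ consists of the $k$-points of a $k$-split unipotent group, then in case (ii) we have $F\subset\Delta_\tau$ and $\mu=m_\tau$.
\end{thm}

The model for this statement is Ratner's theorem on joinings of horocycle flows \cite{R}. In positive characteristic, Einsiedler and Mohammadi \cite{EM} classified the joinings of a maximal horospherical subgroup on two arithmetic quotients of the same group. Measure rigidity is also known for horospherical groups \cite{Mo}, for semisimple groups in large characteristic \cite{EG}, and, by Mohammadi and Salehi Golsefidy \cite{MS}, for semisimple and certain solvable groups in all characteristics. Joinings of higher rank diagonal actions are treated in \cite{ELM}.

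The unipotent groups acting in these works are algebraic, possibly over a closed subfield. Theorem~\ref{joining} allows far smaller ones. For $k=\Fp((1/T))$ we may take $F=V$, with $\Lambda$ spanned over $\Fp$ by the monomials $T^{\lfloor(1+\delta/2)^n\rfloor}$. This discrete group has only $(\log R)^{O(1)}$ elements of size at most $R$.

The average in (ii) cannot be omitted. Let $p$ be odd, $X_i=\SL_2(k)/\SL_2(\Fp[T])$, and $\Lambda=\Fp T+\Fp[T^2]$, and let $u_i$ be the standard upper unipotent group. The substitution $T\mapsto-T$ gives an ergodic joining for which $\mathcal C$ has $p$ elements.

One would like to replace \eqref{gap} by the assumption that $\Lambda$ is unbounded. This is impossible, and doubly exponential growth is the correct threshold.

\begin{thm}\label{sharp}
For all $X_i$ and $u_i$ there is an integer $C_*$ such that the following holds. If $\Lambda$ is spanned over $\Fp$ by $t_1,t_2,\dots$ with $\log|t_1|\ge C_*$ and $|t_{n+1}|\ge|t_n|^{C_*}$, then there is a $V$-invariant ergodic joining other than $m$.
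\end{thm}

If exactly one of $X_1,X_2$ is compact, there are no graph joinings. So in that case Theorem~\ref{joining} is false for $\delta=C_*-1$. We do not determine the critical value of $\delta$.

Theorem~\ref{joining} also applies in the $S$-arithmetic setting.

\begin{cor}\label{Sarith}
Let $G_i'$ be a totally disconnected, locally compact, second countable group and $\tilde\Gamma_i$ a lattice in $G_i\times G_i'$. Suppose \eqref{gap} holds for every $\delta>0$, and let $F$ be as above. Then an $F$-invariant ergodic joining $\mu$ of the spaces $(G_i\times G_i')/\tilde\Gamma_i$ is either the product measure or an average of homogeneous joinings, each invariant under some $\Delta_\tau$. In the latter case, if $F$ is $k$-split, then $\mu$ itself is homogeneous and invariant under some $\Delta_\tau\supset F$.
\end{cor}

When $F$ is a diagonally embedded maximal horospherical group this gives the dichotomy of \cite[Theorem 1.1]{EM}. The description of the stabilizer at the other places, which uses arithmeticity, is in Step 3 of the proof given there.

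\subsection{Outline of the proof}
As in \cite{R,MT,EM}, we follow two nearby generic points until they separate. Along a sparse group their displacement can jump from tiny to huge in one step. In Section~\ref{secbasic} a large deviation estimate rules out such jumps when $\mu\ne m$. This gives invariance under a group whose first coordinate is a full root group. Its second coordinate is not known to be algebraic, so the quasi-regular maps and the entropy argument of \cite{MT,EM} are not available. In Section~\ref{secroot} we instead compare two samples of the displacement, which cancels the unknown time change.

\section{Preliminaries and notation}

\subsection{Conventions}
Embed $\bbg_i$ in $\SL_N$ so that the maximum norm satisfies $\|g^{-1}\|=\|g\|$. On $G_1\times G_2$ use the larger of the two norms. For $\ell>0$ let $K(\ell)=\{g:\|g-1\|\le e^{-\ell}\}$. A function has \emph{level} $\ell$ if it is $K(\ell)$-invariant. If $f$ has level $\ell$, then $f\circ g$ has level $\ell+2\log\|g\|$. The ball $\|g\|\le e^r$ consists of $O(e^{C(r+\ell)})$ cosets of $K(\ell)$. The letters $c,C$ denote positive constants, and $\E$ is the average over a finite set or a compact group.

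The group $G_i$ is perfect and is simple modulo its centre, which has order prime to $p$. It is generated by the unipotent radicals of any two opposite proper parabolic $k$-subgroups \cite[I.1.5, I.2.3]{Mar}. Its proper open subgroups are compact \cite{Pr}.

A closed unipotent group $W$ is an increasing union of compact open subgroups $W_j$, and the averages over $W_j$ form a reverse martingale. So the pointwise ergodic theorem holds. If $\mu$ is $W$-invariant and $\mu(\Omega)\ge1-\eta^2$, the maximal inequality shows that
\begin{equation}\label{star}
\Omega^*=\{z:\E_{v\in W_j}1_\Omega(vz)\ge1-\eta\text{ for all }j\}
\end{equation}
has measure at least $1-\eta$. We always take $\eta<\eta_0/10$, where $\eta_0=2^{-2N^2}$.

\subsection{Mixing}
By the Howe--Moore theorem \cite{HM}, $G_i$ is mixing on $X_i$. Hence the ergodic components of a joining, for a group with two unbounded projections, are joinings.

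Say that joinings $\nu_n$ converge \emph{strongly} if, for each $L^2$ function of one coordinate, its conditional expectations given the other coordinate converge in $L^2$.

\begin{lem}\label{HM}
(a) Suppose that one coordinate of $g_n\in G_1\times G_2$ is bounded and the other tends to infinity. If the joinings $\nu_n$ converge strongly, then $g_n\nu_n\to m$. In particular, both projections are proper on the stabilizer of a joining $\nu\ne m$.

(b) Let $\mu$ be a joining and let $g_n\to1$ in $G_1$. There are random pairs $(z,c)\in X\times G_2$, depending on $n$, such that $z$ and $z'=(g_n,c)z$ both have law $\mu$ and $c\to1$ in probability. The same holds with the factors exchanged.
\end{lem}

\begin{proof}
For (a), apply mixing to the conditional expectations. For (b), let $\mu^x$ be the conditional measure on $X_2$ over $x\in X_1$. Translation is continuous in $L^1(X_1)$. So by dominated convergence $\sum_B\int|\mu^{g_nx}(B)-\mu^x(B)|\,dm_1\to0$, where $B$ runs over the $K(\ell)$-orbits in $X_2$. We can therefore couple $\mu^x$ and $\mu^{g_nx}$ so that the two points lie in the same orbit with probability $1-o(1)$. Now let $\ell\to\infty$ slowly.
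\end{proof}

\begin{prop}\label{decay}
If $\Psi:X_i\times X_i\to[-1,1]$ has level $\ell\ge1$ in each variable, then
$$\Bigl|\int\Psi(y,gy)\,dm_i(y)-\int\Psi\,d(m_i\times m_i)\Bigr|\le Ce^{C\ell}\|g\|^{-c}\qquad(g\in G_i).$$
\end{prop}

\begin{proof}
It suffices to treat $\Psi=f\otimes f'$. Indeed, fix a $K(1)$-orbit $B$ and put $Y_R=\bigcup_{\|h\|\le R}hB$. The product case, for the indicators of $B$ and $X_i\setminus Y_R$, gives $m_i(X_i\setminus Y_R)=O(R^{-c})$. Apply it again to all pairs among the $O((Re^\ell)^C)$ orbits of $K(\ell)$ in $Y_R$, with $R$ a small power of $\|g\|$.

By \cite{BL}, $L^2_0(X_i)$ has no almost invariant vectors, and the product case follows from \cite[Theorems 5.4 and 5.6]{GN}. In view of \cite[Remark 6.3]{Be} we include a proof of this last step when $G_i$ has rank one.

By the Cartan decomposition we may take $g=a^n$, with $a$ in a split torus which we may assume diagonal. Let $U^+,U^-,M$ be the groups expanded, contracted and centralized by $a$. For large $j$ we have $K(j)=U^-(j)M(j)U^+(j)$, where $U^\pm(j)=U^\pm\cap K(j)$ and $M(j)=M\cap K(j)$. Let $P_j$ be the projection onto the $K(j)$-fixed vectors in $L^2_0(X_i)$ and put $T_j=P_jaP_j$. The factorization gives $\langle a^nf,f'\rangle=\langle T_j^nf,f'\rangle$ whenever $U^+(j)M(j)$ fixes $f$ and $U^-(j)M(j)$ fixes $f'$.

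Fix a large $j_0$. Split $L^2_0(X_i)$ into the space $R_{j_0}$ of $M(j_0)$-fixed vectors and, for $j=2j_0,4j_0,\dots$, the spaces $R_j$ of $M(j)$-fixed vectors orthogonal to the $M(j/2)$-fixed ones. A vector of level $\ell$ has components of level $\ell$, and only for $j=O(\ell)$. These become $U^\pm(j)$-fixed after applying $a^{\pm O(\ell)}$. So it is enough to find $n=O(j)$ with $\|T_j^{2n}\|\le e^{-cj}$ on $R_j$.

Now $\langle T_j^{2n}f,f'\rangle=\langle a^nP_jf,a^{-n}P_jf'\rangle$ pairs a vector fixed by $a^nU^+(j)a^{-n}$ with one fixed by $a^{-n}U^-(j)a^n$. For large $n$ these groups generate $G_i$, so the spectral gap settles $j=j_0$. For $j>j_0$ it suffices to prove $\|E^-E^+(1-P_{j/2})\|\le e^{-cj}$, where $E^\pm$ is the average over $U^\pm(1)$. As $\bbg_i$ is simply connected, the conjugates of a highest root vector span its Lie algebra. Hence the product map $(U^-\times U^+)^r\to G_i$ is generically a submersion for some $r$. Outside a set of measure $O(e^{-cj})$, some maximal minor of its differential exceeds $e^{-j/8}$ in absolute value. By Hensel's lemma the image of Haar measure on $(U^-(1)\times U^+(1))^r$ is within $O(e^{-cj})$ of a $K(j/2)$-invariant measure in total variation. Thus
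$$\|E^-E^+(1-P_{j/2})\|^{2r-1}=\|(E^-E^+)^r(1-P_{j/2})\|=O(e^{-cj}).\qedhere$$
\end{proof}

\subsection{Unipotent groups}
The first lemma is the minimum distance argument for Reed--Muller codes.

\begin{lem}\label{RM}
Let a compact group $W$ act continuously on $k^D$ by unipotent operators, and let $0\ne\xi\in k^D$. Then $w\mapsto\|w\xi\|$ attains its maximum on a set of Haar probability at least $2^{-D}$.
\end{lem}

\begin{proof}
Let $f(w)$ be the class of $w\xi$ modulo vectors of norm less than the maximum. The difference $f(wh)-f(w)$ is the class of $w(h-1)\xi$, so by Kolchin's theorem all $D$-fold differences of $f$ vanish. Hence some difference of order $j<D$ is a nonzero constant, and $2^j$ translates of the support of $f$ cover $W$.
\end{proof}

\begin{lem}\label{const}
Let $\alpha$ be a bijection of a topological space all of whose forward orbits converge to one point $o$. Let $\mathcal E$ be a finite dimensional $\alpha$-stable space of continuous $k$-valued functions. Then every bounded $f\in\mathcal E$ is constant.
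\end{lem}

\begin{proof}
We have $f\circ\alpha^n\to f(o)$ pointwise, hence uniformly by finite dimensionality. But $\sup|f\circ\alpha^n-f(o)|$ does not depend on $n$.
\end{proof}

Given a homomorphism $\SL_2\to\bbg_i$, write $\om(s),\om^-(s),a(\xi),w_0$ for the images of
$$\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad\begin{pmatrix}\xi&0\\0&\xi^{-1}\end{pmatrix},\quad\begin{pmatrix}0&-1\\1&0\end{pmatrix},$$
and $W^+$ for the horospherical subgroup of $G_i$ expanded by $a(\xi)$ when $|\xi|>1$.

\begin{lem}\label{lead}
Let $u=u_i$. There are nontrivial $k$-homomorphisms $\SL_2\to\bbg_i$ and $\psi:\bbg_a\to\bbg_i$, and an integer $d\ge1$, such that $\om(k)$ commutes with $W^+$ and with $u(k)$, and
$$u(t)\psi(sb^{-d})u(-t)\in K(\log|b|-CL)\,\om\bigl(s(t/b)^d\bigr)$$
whenever $L\ge1$, $|s|\le e^L$, $|t|\le|b|$ and $\log|b|>CL$.
\end{lem}

\begin{proof}
Let $\gamma$ be the highest root relative to a maximal split torus. By \cite[7.2]{BT1} there is a homomorphism from $\SL_2$, with coroot $\gamma^\vee$, whose upper unipotent group $\om_0$ is embedded in the root group of $\gamma$ and is scaled by the torus through $\gamma$. This root group commutes with all positive root groups, and hence with the horospherical group of $\gamma^\vee$.

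Take $t_n\to\infty$ and Cartan decompositions $u(t_n)=k_na_nk_n'$ with $k_n\to k_\infty$ and $k_n'\to k_\infty'$. Then $\gamma_n=\gamma(a_n)\to\infty$. Put $\psi=(k_\infty')^{-1}\om_0k_\infty'$. For fixed $s$ we have $k_n'\psi(s/\gamma_n)(k_n')^{-1}=\om_0(s/\gamma_n)\epsilon_n$ with $\|\epsilon_n-1\|=o(|\gamma_n|^{-1})$. In root coordinates on the big cell \cite[21.20]{B}, conjugation by $a_n$ expands by at most $|\gamma_n|$, so $a_n\epsilon_na_n^{-1}\to1$. Conjugate our $\SL_2$ by $k_\infty$. Then
$$u(t_n)\psi(s/\gamma_n)u(-t_n)\to\om(s).$$

Write $u(t)\psi(s)u(-t)=\sum_jQ_j(t)s^j$ and $\om(s)=\sum_jY_js^j$, so that $Y_1\ne0$ and $Q_j(t_n)\gamma_n^{-j}\to Y_j$. With $d=\deg Q_1$, the ratio $t_n^d/\gamma_n$ has a nonzero limit, and so $\deg Q_j\le dj$. After rescaling $\psi$, the polynomial $u(t)\psi(s)u(-t)-\om(st^d)$ involves only monomials $s^jt^l$ with $l<dj$. This is the estimate. Applying it at $t+b$ and letting $b\to\infty$ gives $u(t)\om(s)u(-t)=\om(s)$.
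\end{proof}

By Proposition~\ref{decay} there is $C_1$ such that, for large $\ell$ and $|f|\le1$ of level $\ell$,
\begin{equation}\label{rootmix}
\E_{|s|\le e^{C_1\ell}}\Bigl|\langle f\circ\om(s),f\rangle-\Bigl(\int f\Bigr)^2\Bigr|\le e^{-4\ell}.
\end{equation}

\section{Polynomial like behaviour along sparse groups and the basic lemma}\label{secbasic}

Assume \eqref{gap}. Replace $\Lambda$ by the span of one element of each absolute value $\ge1$ occurring in it. Then \eqref{gap} still holds, and the groups $\Lambda_r=\{t\in\Lambda:|t|\le e^r\}$ are finite.

\subsection{Large deviations}
In this subsection $Y=X_2$ and $u=u_2$, integrals are with respect to $m_2$, and constants depend only on $Y$ and $u$. We obtain multiple mixing by shearing, as in \cite{Mz,BEG}. The point of the next lemma is that the number of factors is quadratic in $j$, while the logarithmic size of the configuration is linear in $j$.

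\begin{lem}\label{comb}
There is $C_0$ with the following property. Let $j\ge1$ and $\delta\le1/(C_0j)$. For all large $\ell$ there is a set $T\subset\Lambda_{C_0j\ell}$ of $j^2$ elements such that
$$\Bigl|\int\prod_{t\in T}f_t\circ u(t)-\prod_{t\in T}\int f_t\Bigr|\le e^{-\ell}$$
for all functions $|f_t|\le1$ of level $\ell$.
\end{lem}

\begin{proof}
Fix a large constant $C_2$. Call $b_1,\dots,b_j\in\Lambda$ an $(\ell,\ell')$-\emph{comb} if $\log|b_1|\ge\ell'+C_2\ell$ and $\log|b_{i+1}/b_i|\ge C_2\ell$. Suppose that the functions $|B_i|\le1$ have level $\ell'$ and are invariant under $\om(s)$ for $|s|\le e^{-2\ell}$. Then
\begin{equation}\label{peel}
\Bigl|\int\prod_iB_i\circ u(b_i)-\prod_i\int B_i\Bigr|\le\sum_i\Bigl\|\E_{|s|\le e^{C_1\ell}}B_i\circ\om(s)-\int B_i\Bigr\|_2.
\end{equation}
Indeed, translate the variable of integration by $\psi(sb_j^{-d})$. By Lemma~\ref{lead} this replaces $B_j$ by $B_j\circ\om(s)$ and leaves the other factors unchanged. Average over $s$ and induct on $j$. The square of the $i$-th norm in \eqref{peel} is $\E_s\langle B_i\circ\om(s),B_i\rangle-(\int B_i)^2$. So by \eqref{rootmix} the right side is at most $je^{-2\ell}$ when $\ell'=\ell$.

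Choose $\ell_1=O(\ell)$ with $\ell_1\ge2\ell$, so that $f\cdot(f\circ\om(s))$ has level $\ell_1$ whenever $f$ has level $\ell$ and $|s|\le e^{C_1\ell}$. Let $T_1\subset\Lambda_{O(j\ell)}$ be an $(\ell_1,\ell_1)$-comb. A function $B=\prod_{t\in T_1}f_t\circ u(t)$ then has level $\ell'=O(j\ell)$, and we take $\ell'$ large enough that $T_1\subset\Lambda_{\ell'}$. Since $\om$ commutes with $u$, the function $B$ is invariant under $\om(s)$ for $|s|\le e^{-2\ell}$, and the case just proved gives
$$\int B=\prod_t\int f_t+O(je^{-4\ell}),\qquad\langle B\circ\om(s),B\rangle=\prod_t\langle f_t\circ\om(s),f_t\rangle+O(je^{-4\ell}).$$
By \eqref{rootmix}, $\|\E_sB\circ\om(s)-\int B\|_2^2=O(je^{-4\ell})$.

Let $T_2\subset\Lambda_{O(j\ell)}$ be an $(\ell,\ell')$-comb and put $T=T_1+T_2$. Applying \eqref{peel} to $T_2$ gives a total error $O(j^2e^{-2\ell})$. The implied constants do not depend on $j$, and they determine $C_0$. Both combs exist because, by \eqref{gap}, each interval $[r,r+\ell]$ with $\ell\le r\le C_0j\ell$ contains $\log|t|$ for some $t\in\Lambda$.
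\end{proof}

For a family $\mathcal F$ of functions $Y\to[-1,1]$ and $\la>0$ put
$$P(r,\la)=\frac1\la\log\sup_{f_t\in\mathcal F}\int\exp\bigl(\la\,\E_{t\in\Lambda_r}f_t\circ u(t)\bigr).$$
By Jensen's inequality $P$ is nonincreasing in $r$ and nondecreasing in $\la$. Also $P\ge-1$, and $P(r,\la)\le\sup_{\mathcal F}\int f+\la$ for $\la\le1$.

\begin{lem}\label{descent}
There are $A>1$ and $\theta_0>0$ such that the following holds for small $\delta$. If $\mathcal F$ has level $\ell$, where $r^{1/4}\le\ell\le r$, and $1\le\la\le\theta_0r$, then
$$P(r,\la)\le P\bigl(\ell,\la(A\ell/r)^{3/2}\bigr)+o(1)$$
uniformly as $r\to\infty$. In particular, if $\mathcal F$ has level $r^{1/4}$, then
\begin{equation}\label{low}
P(r,\theta_0r)\le\sup_{\mathcal F}\int f+o(1).
\end{equation}
\end{lem}

\begin{proof}
The functions $g_t=\E_{t'\in\Lambda_\ell}f_{t+t'}\circ u(t')$ have level $C_3\ell$ for some $C_3\ge1$. Fix $j$ so large that $A=C_0C_3j$ satisfies $j^2\ge A^{3/2}$. Let $T\subset\Lambda_{A\ell}$ be given by Lemma~\ref{comb} at level $C_3\ell$. We have
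$$\E_{t\in\Lambda_{A\ell}}f_t\circ u(t)=\E_{t\in\Lambda_{A\ell}}\bigl(\E_{b\in T}\,g_{t+b}\circ u(b)\bigr)\circ u(t).$$
Apply Jensen's inequality to the outer average, and Lemma~\ref{comb} to the functions $\exp(\la(g_{t+b}-1)/j^2)$. This gives $e^{\la P(A\ell,\la)}\le e^{\la P(\ell,\la/j^2)}+e^{\la-\ell}$. Hence
$$P(A\ell,\la)\le P(\ell,\la/j^2)+\la^{-1}e^{-\ell/2}\qquad\text{for }\la\le\ell/4.$$
Put $\theta_0=1/(4A^2)$ and $h=\lfloor\log_A(r/\ell)\rfloor$. Starting from $P(r,\la)\le P(A^h\ell,\la)$, apply the last inequality $h$ times. The second argument stays above $r^{-2}$, so the errors add up to $o(1)$. Finally $j^{-2h}\le(A\ell/r)^{3/2}$. For $\ell=r^{1/4}$ the resulting second argument tends to $0$, which gives \eqref{low}.
\end{proof}

For a point $z$ in a space on which $\Lambda$ acts, let $\mathcal A_r(z)$ be the uniform measure on its $\Lambda_r$-orbit. Given $\delta_1>0$ and an integer $r$, put
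$$\W_r=\{w\in G_2:\log\|w\|\le\delta_1r,\ u(t)wu(-t)\in K(r)w\text{ for all }t\in\Lambda_r\}.$$

\begin{prop}\label{LD}
There is $\delta_1\in(0,1/3)$ such that the following holds for all small $\delta$, every $n\ge1$ and almost every $\mathbf y\in Y^n$. If $r_i\to\infty$, $w_i\in\W_{r_i}$ and $w_i\to\infty$, then
$$\limsup_i\mathcal A_{r_i}(\mathbf y,w_iy_1)(O)\le m_2^{n+1}(O)+\tfrac12$$
for every compact open set $O\subset Y^{n+1}$.
\end{prop}

\begin{proof}
Fix $\ell_0$. Consider all $\Phi:Y\times Y\to[-1,1]$ of level $\ell_0$ with $\int\Phi(y,y')\,dy'=0$ for each $y$. For $w\in\W_r$ with $L=\log\|w\|\ge\ell_0$, let $\mathcal F$ consist of the functions $y\mapsto\Phi(y,wy)$. They have level $3L$. We claim that for some $\theta>0$ independent of $\ell_0$,
\begin{equation}\label{claim}
P(r,\theta r)\le o(1)\quad\text{as }L\to\infty,\text{ uniformly in }r\text{ and }w.
\end{equation}

If $3L\le r^{1/4}$, this follows from \eqref{low} and Proposition~\ref{decay}. Otherwise let $\epsilon>0$ be a small constant, $\theta=\theta_0\epsilon/(3A^{3/2})$ and $\la=\theta_0\epsilon L$. Lemma~\ref{descent} with $\ell=3L$, together with monotonicity, gives
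$$P(r,\theta r)\le P(\epsilon L,\la)+o(1).$$
As $w\in\W_r$, the integrand defining the right side is $\Psi(y,wy)$, where
$$\Psi(y,y')=\exp\bigl(\la\,\E_{t\in\Lambda_{\epsilon L}}\Phi_t(u(t)y,u(t)y')\bigr).$$
This function has level $\ell_0+O(\epsilon L)$ and is at most $e^\la$. For small $\epsilon$, Proposition~\ref{decay} gives $\int\Psi(y,wy)\,dy=\iint\Psi+o(1)$. For each fixed $y$, \eqref{low} gives $\int\Psi(y,y')\,dy'\le e^{o(\la)}$, uniformly in $y$. This proves \eqref{claim}.

Now let $O$ have level $\ell_0$. Write $1_O=\Phi+\bar\Phi$, where $\bar\Phi$ is the integral of $1_O$ in the last variable. The averages of $\bar\Phi$ tend to $m_2^{n+1}(O)$ almost everywhere. Fix $y_2,\dots,y_n$. For $w\in\W_r$ of large norm, \eqref{claim} and Markov's inequality show that the set of $y_1$ with $\mathcal A_r(\mathbf y,wy_1)(\Phi)>1/2$ has measure at most $e^{-\theta r/4}$. This set depends only on $K(\ell_0)w$, and there are $O_{\ell_0}(e^{C\delta_1r})$ such cosets. Choose $\delta_1$ with $C\delta_1<\theta/4$, and apply the Borel--Cantelli lemma to each of the countably many sets $O$.
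\end{proof}

\subsection{The basic lemma}
Fix a metric for the weak topology on probability measures on $X$. The following lemma says that a typical point cannot be moved a long way along its fibre to another nearly generic point.

\begin{basic}
Let $\mu\ne m$ be a $V$-invariant ergodic joining. Let $\mathcal D$ be a compact subset of the centralizer of $u_1(k)$, and put $\mathfrak M=\{(g,1)\mu:g\in\mathcal D\}$. Let $E_M$ be the set of $z\in X$ for which there are $r\ge M$ and $w\in\W_r$ with $\|w\|\ge M$ and $\operatorname{dist}(\mathcal A_r((1,w)z),\mathfrak M)<1/M$. Then $\mu(E_M)\to0$ as $M\to\infty$.
\end{basic}

\begin{proof}
Suppose that $E=\bigcap_ME_M$ has positive measure. We construct ergodic measures $\nu_n$ on $X_1\times Y^n$ for which $\mathbf y$ has law $m_2^n$, the pair $(x,y_1)$ has law $\mu$, and for $i\ge2$ the pair $(x,y_i)$ has law $(g_i,1)\mu\in\mathfrak M$.

Put $\nu_1=\mu$. Given $\nu_n$, choose a $\nu_n$-generic point $(x,\mathbf y)$ with $(x,y_1)\in E$ and $\mathbf y$ as in Proposition~\ref{LD}. Let $r_i,w_i$ witness that $(x,y_1)\in E_i$, and take a limit point of $\mathcal A_{r_i}(x,\mathbf y,w_iy_1)$. It is an invariant probability measure extending $\nu_n$, and its $(x,y_{n+1})$-marginal is some $(g_{n+1},1)\mu\in\mathfrak M$. By Proposition~\ref{LD} its marginal on $Y^{n+1}$ is not singular to $m_2^{n+1}$. The measures $\nu_n$, $(g_{n+1},1)\mu$ and $m_2^{n+1}$ are ergodic, so some ergodic component has all three as marginals. Call it $\nu_{n+1}$.

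Since $\mu\ne m$, there are bounded functions $\chi,\varphi$ of finite level with $\int\varphi=0$ and $\alpha=\int\chi\otimes\varphi\,d\mu\ne0$. In $L^2(\nu_n)$ the functions $\varphi(y_i)$ are orthogonal, and $\langle\chi(g_i^{-1}x),\varphi(y_i)\rangle=\alpha$ for $i\ge2$. There are only finitely many functions $\chi\circ g^{-1}$ with $g\in\mathcal D$. For large $n$ this contradicts Bessel's inequality.
\end{proof}

From now until Section~\ref{secsharp}, the objects of Lemma~\ref{lead} are those attached to $u_1$.

\begin{prop}\label{root}
If $\delta$ is small in terms of $X_2$ and $u_2$, then every $V$-invariant ergodic joining $\mu\ne m$ is invariant under a closed unipotent group $H\subset G_1\times G_2$ whose projection to $G_1$ is $\om(k)$.
\end{prop}

\begin{proof}
Fix $t_n\in\Lambda$ tending to infinity, and a nonprincipal ultrafilter. Let $s\in k$ and $g_n=\psi(st_n^{-d})$. By Lemma~\ref{lead} the polynomial $Q_1(t)=u_1(t)g_nu_1(-t)$ has norm at most some $B$ on $|t|\le|t_n|$, and $Q_1(t_n)\to\om(s)$.

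Apply the Basic Lemma with $\mathcal D$ the ball of radius $B$ in the centralizer. Choose $M>1$ and a compact set $\Omega$ disjoint from $E_M$, of measure at least $1-\eta^2$, on which $\mathcal A_r(z)\to\mu$ uniformly. By Lemma~\ref{HM}(b) there are points $z_n$ and $z_n'=(g_n,c_n)z_n$ in $\Omega^*\cap v(-t_n)\Omega$ with $c_n\to1$. Put $Q_2(t)=u_2(t)c_nu_2(-t)$. We claim that for large $n$,
$$\|Q_2(t)\|<M\quad\text{for all }t\in\Lambda\text{ with }|t|\le|t_n|.$$

If not, pass to a subsequence and let $R\le\log|t_n|$ be least with $\max_{\Lambda_R}\|Q_2\|\ge M$. Then $R\to\infty$. Let $D$ be a bound for $\deg Q_2$ depending only on $u_2$. By \eqref{gap} there are $D+1$ elements of $\Lambda$ with distinct absolute values in $[e^{R-O(\delta R)},e^R)$. Lagrange interpolation at these points gives $\|Q_2(t)\|\le Me^{O(\delta R)}$ for all $t\in k$ with $|t|\le e^R$. Consequently
$$\|Q_2(t+t')Q_2(t)^{-1}-1\|\le M^2e^{O(\delta R)-R}|t'|\qquad(|t|,|t'|\le e^R).$$
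Put $r=\lfloor R/3\rfloor$. For small $\delta$ and large $n$ we get $Q_2(t)\in\W_r$ for all $t\in\Lambda_R$. In the same way $Q_1(t)$ commutes with $u_1(\Lambda_r)$ modulo $K(r)$.

By Lemma~\ref{RM} and \eqref{star} there is $t\in\Lambda_R$ with $\|Q_2(t)\|\ge M$ and $v(t)z_n,v(t)z_n'\in\Omega$. Along a subsequence $Q_1(t)\to g\in\mathcal D$, and then
$$\mathcal A_r\bigl((1,Q_2(t))v(t)z_n\bigr)=\mathcal A_r\bigl((Q_1(t)^{-1},1)v(t)z_n'\bigr)\to(g^{-1},1)\mu.$$
So $v(t)z_n\in E_M$ for large $n$. This contradiction proves the claim.

Let $w_s$ be the limit of $Q_2(t_n)$ along the ultrafilter. The polynomial $u_2(t)w_su_2(-t)$ is bounded on $\Lambda$, hence constant. Thus $(\om(s),w_s)$ commutes with $V$. It maps one point of $\Omega$ to another, so it preserves $\mu$. The limits along the ultrafilter of bounded sequences $u_2(t_n)c_nu_2(-t_n)$ with $c_n\to1$ form a group, whose elements are unipotent by continuity of the characteristic polynomial. So we may take for $H$ the closed group generated by the elements $(\om(s),w_s)$.
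\end{proof}

\section{Joining classification for the action of a root group}\label{secroot}

\begin{prop}\label{graph}
Let $H\subset G_1\times G_2$ be a closed unipotent group whose projection to $G_1$ is $\om(k)$. Let $\mu$ be an $H$-invariant joining, and $S$ a Borel set with $\mu(S)=1$ and $m(S)=0$. Then $m_\tau(S)=1$ for some graph joining $m_\tau$.
\end{prop}

The proof occupies this section. We may assume that $\mu$ is $H$-ergodic. Define $t:H\to k$ by $v_1=\om(t(v))$. By Lemma~\ref{HM}(a) this surjective homomorphism is proper, and it is open. For $j\ge0$ put
$$H_j=\{v\in H:|t(v)|\le e^j\},\qquad|g|_j=\sup_{v\in H_j}\|vgv^{-1}\|.$$
We allow $j=\infty$, and regard $G_i$ as a subgroup of $G_1\times G_2$. For $\kappa\in k^\times$ let $\hat H_\kappa=\{(v,v')\in H\times H:t(v')=\kappa t(v)\}$. Let $Z_\kappa$ be the set of $g\in G_1\times G_2$ such that $vgv'^{-1}$ is bounded on $\hat H_\kappa$. Then $Z=Z_1=\{g:|g|_\infty<\infty\}$ is a group containing $H$.

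Call $H$ \emph{self-similar} if it is normalized by some $b=(a(\xi_0),b_2)$ such that $b^{-n}vb^n\to1$ for all $v\in H$.

\begin{lem}\label{comp}
There are a disintegration $\mu=\int\mu_z\,d\mu(z)$ into joinings carried by $S$ and, for each $\kappa$, a conull set $\Xi_\kappa$ such that
$$\mu_{gz}=g\mu_z\quad\text{whenever }g\in Z_\kappa\text{ and }z,gz\in\Xi_\kappa.$$
The set $Z\Xi_1$ is $m$-null. If $H$ is self-similar, one can take $\mu_z=\mu$.
\end{lem}

\begin{proof}
Let $\mu_z$ be the conditional measures for the $\sigma$-algebra generated by the sets invariant under some open subgroup of finite index in $H$. By separability, one decreasing sequence $H^i$ of such subgroups suffices to generate it, and then so does any smaller sequence. For any such sequence and almost every $z$,
\begin{equation}\label{iter}
\lim_i\lim_j\E_{v\in H^i\cap H_j}f(vz)=\mu_z(f)
\end{equation}
for all locally constant $f$ of compact support. In particular $\mu_z$ is a joining.

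The group $\hat H_\kappa$ acts linearly on pairs of matrices by $g\mapsto vgv'^{-1}$. On the subspace of vectors with bounded orbit it acts through a subgroup of a profinite group. Choose decreasing open subgroups $\hat H^i\subset H^i\times H^i$, of finite index in $\hat H_\kappa$, whose action on this subspace tends to the trivial one. Both projections of $\hat H^i$ are open of finite index in $H$. Let $\Xi_\kappa$ be the set where $\mu_z$ is a joining carried by $S$ and \eqref{iter} holds for both sequences of projections.

For $g\in Z_\kappa$ and large $i$ we have $f(vgz)=f(gv'z)$ on $\hat H^i$. So for $z\in\Xi_\kappa$, the limit \eqref{iter} at $gz$ along the first projections is $g\mu_z(f)$. This proves the first assertion. It proves the second as well, since $g\mu_z\ne m$, whereas the limit is $m$ at $m$-almost every point.

If $H$ is self-similar, then $\hat H_\kappa$ fixes every vector with bounded orbit by Lemma~\ref{const}. The argument then works with $H^i=H$ and $\hat H^i=\hat H_\kappa$.
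\end{proof}

By Lusin's theorem choose a compact $\Omega\subset\Xi_1$, of measure at least $1-\eta^2$, on which $z\mapsto\mu_z$ is strongly continuous. Define $\Omega^*$ by \eqref{star} using the groups $H_j$, and intersect it with $\Xi_1$.

\begin{lem}\label{proper}
(a) For every $B$ there is $M(B)>1$ with the following property. If $g\in Z$, $g\Omega\cap\Omega\ne\emptyset$, and one coordinate of $g$ has norm at most $B$, then $\|g\|<M(B)$.

(b) Let $h_n\in G_1\times G_2$ have one coordinate bounded, and let $j_n\to\infty$. Suppose that for each $n$ there are random points $\zeta,\zeta'$ of law $\mu$ such that, with probability at least $1/2$, we have $h_n\zeta'=w\zeta$ for some $w$ with $|w|_{j_n}\le B$. Then $h_n$ is bounded.
\end{lem}

\begin{proof}
If (a) fails, we get $g_n\mu_{z_n}=\mu_{z_n'}$ with $z_n,z_n'$ convergent in $\Omega$ and $g_n$ as in Lemma~\ref{HM}(a). The left side tends to $m$ and the right side does not.

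For (b), the compact sets $\Omega_j=\{w:|w|_j\le B\}\Omega$ decrease to a subset of $Z\Omega$. So $m(\Omega_j)<1/4$ for some $j$. But $h_n\mu(\Omega_j)\ge1/2-\eta^2$ for large $n$, so no subsequence of $h_n\mu$ tends to $m$. Now apply Lemma~\ref{HM}(a).
\end{proof}

\begin{lem}\label{exit}
The following hold for $i=1,2$.
\begin{itemize}
\item[(a)] If $g_n\to1$ in $G_i$ and $|g_n|_{j_n}$ is bounded, then $|g_n|_{j_n+1}$ is bounded.
\item[(b)] Let $g_n=(g_{n,1},g_{n,2})\to1$ with $g_n\Omega^*\cap\Omega^*\ne\emptyset$, and let $j_n\le\infty$. If $|g_{n,3-i}|_{j_n}\le B$, then $|g_{n,i}|_{j_n}<M(B)$ for large $n$.
\end{itemize}
\end{lem}

\begin{proof}
We first show that (a) implies (b) for the same $i$. If (b) fails, then along a subsequence there are finite $l_n\le j_n$ with $|g_{n,i}|_{l_n-1}<M(B)\le|g_{n,i}|_{l_n}$, and $l_n\to\infty$. By (a), $|g_n|_{l_n}$ is bounded. Let $z_n,g_nz_n\in\Omega^*$. By Lemma~\ref{RM} some $v_n\in H_{l_n}$ moves both points into $\Omega$ and has $\|v_ng_{n,i}v_n^{-1}\|\ge M(B)$. A limit point of $v_ng_nv_n^{-1}$ lies in $Z$ and contradicts Lemma~\ref{proper}(a).

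For $i=1$, (a) holds because $\om(t)g\,\om(-t)$ is a polynomial of bounded degree in $t\in k$.

It remains to prove (a) for $i=2$. Let $c_n\to1$ in $G_2$ with $|c_n|_{j_n}$ bounded. We may assume $j_n\to\infty$. By Lemma~\ref{HM}(b) take $z$ and $z'=(g,c_n)z$ of law $\mu$, with $g\to1$ in probability. By (b) and (a) for $i=1$, there is $B'$ such that $|g|_{j_n+1}\le B'$ with probability at least $1/2$ for large $n$. For any $v_n\in H_{j_n+1}$ we have
$$(v_nc_n^{-1}v_n^{-1})\,v_nz'=(v_ngv_n^{-1})\,v_nz.$$
Lemma~\ref{proper}(b) shows that $v_nc_nv_n^{-1}$ is bounded.
\end{proof}

We now displace in the direction opposite to $\om$. Let $0\ne s_n\to0$ and $g_n=\om^-(s_n)$, and take $z'=(g_n,c)z$ as in Lemma~\ref{HM}(b). Let $\G_n$ be the event that $z,z'\in\Omega^*$ and $c\in K(\ell_n)$. Here $\ell_n\to\infty$ so slowly that $\G_n$ has probability at least $1-3\eta$ for large $n$. Fix one outcome $(\tilde z_n,\tilde c_n)$ in $\G_n$.

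Call $(v,v')\in H\times H$ \emph{matched} if $\alpha=1+s_nt(v)\ne0$ and $t(v')=t(v)/\alpha$. For such a pair put
$$f(c)=v(g_n,c)v'^{-1}.$$
Its first coordinate is the image of $\left(\begin{smallmatrix}\alpha&0\\s_n&1/\alpha\end{smallmatrix}\right)$, and
\begin{equation}\label{two}
vz'=f(c)\,v'z,\qquad f(c)f(\tilde c)^{-1}=v\,c\tilde c^{-1}v^{-1}.
\end{equation}
The right side of the second identity does not involve $v'$.

\begin{lem}\label{key}
(a) For every $i$, the quantity $|c\tilde c_n^{-1}|_{i-\log|s_n|}$ is bounded on $\G_n$, uniformly in $n$.

(b) Let $\xi\in k^\times$, and let $(v_n,v_n')$ be matched with $1+s_nt(v_n)=\xi$. Then $f(c)$ is bounded on $\G_n$, uniformly in $n$. Its limit points lie in $Z_{\xi^{-2}}$ and have first coordinate $a(\xi)$.
\end{lem}

\begin{proof}
We begin with an observation. Suppose that $j_n\to\infty$ and that $|c\tilde c_n^{-1}|_{j_n}$ is uniformly bounded on $\G_n$. Take any matched pairs with $v\in H_{j_n}$ and $|\alpha|=|\xi|$. By \eqref{two},
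$$f(\tilde c_n)\,v'z=(v\,\tilde c_nc^{-1}v^{-1})\,vz'.$$
So $f(\tilde c_n)$ is bounded by Lemma~\ref{proper}(b). Hence $f(c)$ is bounded, uniformly over $\G_n$ and over all such pairs.

Let $(v_n,v_n')$ be such pairs with $\alpha\to\xi$, and let $f$ be a limit point of $f(c)$. Replacing $t(v_n)$ by $t(v_n)+t_0$ changes the matched value by $\xi^{-2}t_0+o(1)$. So for $(r,r')\in\hat H_{\xi^{-2}}$ there are $r_n'\to r'$ such that $(rv_n,r_n'v_n')$ is matched. The uniform bound passes to $rfr'^{-1}$, and therefore $f\in Z_{\xi^{-2}}$. In particular (a) implies (b).

To prove (a), let $M=M(1)$. By Lemma~\ref{exit}(a) it is enough to find one, possibly negative, $i$ for which the quantity in (a) is less than $M^2$ for large $n$. If there is none, then along a subsequence there are $j_n\to\infty$ with $e^{j_n}|s_n|\to0$ and
$$\sup_{\G_n}|c\tilde c_n^{-1}|_{j_n-1}<M^2\le\sup_{\G_n}|c\tilde c_n^{-1}|_{j_n}.$$
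The right side is bounded by Lemma~\ref{exit}(a), so the observation applies with $\xi=1$. Choose an outcome $(z,c)$ attaining the supremum on the right.

The map $t\mapsto t/(1+s_nt)$ is an isometry of the ball $|t|\le e^{j_n}$ onto itself. So the matched pairs in $H_{j_n}\times H_{j_n}$ carry a probability measure with both marginals Haar. By Lemma~\ref{RM} and since $4\eta<\eta_0$, there is a matched pair such that
$$\|v\,c\tilde c_n^{-1}v^{-1}\|\ge M^2\quad\text{and}\quad vz',\ v'z,\ v\tilde z_n',\ v'\tilde z_n\in\Omega.$$
Limit points $f,\tilde f$ of $f(c),f(\tilde c_n)$ lie in $Z$, have first coordinate $1$, and each maps a point of $\Omega$ into $\Omega$. By Lemma~\ref{proper}(a), $\|f\tilde f^{-1}\|<M^2$. This contradicts \eqref{two}.
\end{proof}

In (b) the points $v_nz'$ and $v_n'z$ have law $\mu$. So outside an event of arbitrarily small probability they lie in a fixed compact subset of $\Xi_{\xi^{-2}}$, which may be taken inside any prescribed conull set. For limit points $f$ of $f(c)$ and $\zeta$ of $v_n'z$ along such outcomes in $\G_n$, Lemma~\ref{comp} gives
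\begin{equation}\label{torus}
f\mu_\zeta=\mu_{f\zeta},\qquad f_1=a(\xi).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{graph}]
\textbf{\textit{Step 1:}} We may assume that $H$ is self-similar.

Apply Lemma~\ref{exit}(b) with $j_n=\infty$. It gives $\ell$ such that $c\in Z$ whenever $c\in K(\ell)$ and $z,(1,c)z\in\Omega^*$. In that case $\mu_{(1,c)z}=(1,c)\mu_z$. Letting $\eta\to0$ we obtain:
\begin{itemize}
\item[$(\dagger)$] For almost every $x$, the conditional measure $\mu^x$ is carried by countably many sets, in each of which any two points differ by some $c\in G_2$ with $\mu_{(1,c)z}=(1,c)\mu_z$.
\end{itemize}
Write $[\nu]$ for the $G_2$-orbit of a joining $\nu$. The group $G_1$ acts on these classes. Since every $\mu_z$ has first marginal $m_1$, the random variables $x$ and $\mu_z$ are independent. So by $(\dagger)$ the class $[\mu_z]$ takes countably many values almost surely. By ergodicity these values form one finite $\om(k)$-orbit $\mathfrak F$.

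By \eqref{torus}, $a(\xi)\mathfrak F\cap\mathfrak F\ne\emptyset$ for every $\xi$. Thus $k^\times$ is covered by finitely many cosets of stabilizers of classes in $\mathfrak F$, and some class is fixed by an element $a(\xi_0)$ with $|\xi_0|>1$. The stabilizer of this class in $G_1$ is closed by Lemma~\ref{HM}(a). It meets $\om(k)$ in a subgroup of finite index, hence an open one, which is normalized by $a(\xi_0)$. So it contains $\om(k)$, and $\mathfrak F$ is a single class.

Choose $\nu=\mu_z$ in this class and let $L$ be its stabilizer. Then $L$ contains some $b=(a(\xi_0),b_2)$. Put
$$H'=\{v\in L:v_1\in\om(k),\ b^{-n}vb^n\to1\}.$$
This is a closed unipotent group normalized by $b$. We check that it projects onto $\om(k)$; compare \cite{BW}. Let $v\in L$ with $v_1\in\om(k)$, and let $T$ be conjugation by $b_2^{-1}$ on matrices. By properness $T^nv_2$ is bounded for $n\ge0$. So $v_2=v_<+v_=$, where the summands belong to the eigenvalues of $T$ of absolute value $<1$ and $=1$. On the second part the powers of $T$ lie in a compact group. Hence $T^{n_i}v_2\to v_=$ for some $n_i\to\infty$, and $(1,v_=)\in L$. The elements $T^nv_=$ stay in the compact group $L\cap G_2$, so $(v_1,v_=^{-1}v_2)\in H'$.

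Replace $H$ by $H'$, and $\mu$ by an $H'$-ergodic component of $\nu$ carried by $S$. From now on $\mu_z=\mu$. We let $L$ be the stabilizer of this $\mu$ and $L_i$ its projections, and put $C=L\cap G_2$, a compact group. By \eqref{torus}, $L_1$ contains $a(k^\times)\om(k)$.

\medskip
\textbf{\textit{Step 2:}} $w_0\in L_1$.

Take $s_n=\xi_0^{-2n}$. For $v\in H$ put $v_n=b^nvb^{-n}$, so that $s_nt(v_n)=t(v)$. Let $c,\tilde c$ be independent outcomes conditioned on $\G_n$, and define the random function
$$D_n(v)=v_n\,c\tilde c^{-1}v_n^{-1}\in G_2.$$
Its entries lie in the finite dimensional space spanned by the matrix coefficients of the conjugation action of $H$. By Lemma~\ref{key}(a) they lie in a fixed compact subset of this space. Let $D$ be a limit in law along a subsequence.

If $t(v)\ne-1$, then \eqref{two} and \eqref{torus} show that $D(v)\in C$ almost surely. By continuity $D$ is almost surely bounded, and so constant by Lemma~\ref{const}. Since $D(1)=1$, we conclude that $D_n(v)\to1$ in probability for every $v\in H$.

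Now take $v$ with $t(v)=-1$. By Fubini's theorem we may fix values $\tilde c=\tilde c_n$ for which this convergence persists. A matrix computation gives $\om(-1/s_n)\om^-(s_n)\in w_0a(k^\times)\om(k)$. So there is $l_n\in L$ such that $h_n=v_n(g_n,\tilde c_n)l_n^{-1}$ has first coordinate $w_0$. We have
$$v_nz'=(1,D_n(v))\,h_n\,l_nz,$$
and both $v_nz'$ and $l_nz$ have law $\mu$. Hence every limit point of $h_n\mu$ is within $3\eta$ of $\mu$ in total variation. Letting $\eta\to0$, we find a sequence of elements $h$ with first coordinate $w_0$ and $h\mu\to\mu$. It is bounded by Lemma~\ref{HM}(a), and its limit points lie in $L$.

\medskip
\textbf{\textit{Step 3:}} $L_1=G_1$.

Let $g_n\to1$ in $W^+$. As $W^+$ commutes with $\om(k)$, Lemmas~\ref{HM}(b) and~\ref{exit}(b) give, for large $n$, elements $(g_n,c_n)\in Z$ mapping a point of $\Omega^*$ into $\Omega^*$. They lie in $L$ by Lemma~\ref{comp}. So $L_1$ contains a neighbourhood of $1$ in $W^+$, and conjugating by $a(\xi_0)$ gives $W^+\subset L_1$. Finally $W^+$ and $w_0W^+w_0^{-1}$ generate $G_1$.

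\medskip
\textbf{\textit{Step 4:}} $\mu$ is a graph joining.

By $(\dagger)$, almost every $\mu^x$ is carried by countably many $C$-orbits. By Fubini's theorem there is such an $x$ with $\mu^{g_1x}=g_2\mu^x$ for almost all $g\in L$. Since $L_1=G_1$, some $L$-orbit has positive measure. It has full measure by ergodicity, and it is closed \cite[Theorem 1.13]{Rag}.

Now $L_2$ has a conull orbit in $X_2$, so it has positive Haar measure and is open. It is noncompact, so $L_2=G_2$. The groups $L\cap G_i$ are compact and normal in $G_i$, hence central. Therefore $L$ induces an isomorphism between the quotients of $G_1$ and $G_2$ by their centres. By Borel and Tits \cite[8.11]{BT2} it is induced by an isomorphism $\tau$ of the kind described in the introduction; exceptional isogenies do not occur because $k$ is not perfect. As $G_1$ is perfect, $\Delta_\tau=[L,L]$, a subgroup of finite index in $L$.

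The homomorphism $v\mapsto v_2\tau(v_1)^{-1}$ maps the $p$-group $H$ to the centre of $G_2$, so it is trivial. Thus $H\subset\Delta_\tau$, and by ergodicity $\mu$ is carried by a single closed $\Delta_\tau$-orbit.
\end{proof}

\section{Proof of Theorem~\ref{joining} and Corollary~\ref{Sarith}}

\begin{proof}[Proof of Theorem~\ref{joining}]
We may assume that $F$ is closed and $\mu\ne m$. Write $F$ as an increasing union of compact open subgroups $F_j$, and let $S$ be the set of points generic for $\mu$ along $F_j$. Since $m$ is $F$-ergodic, $m(S)=0$. Shrink $\Lambda$ as in Section~\ref{secbasic} and choose a $V$-ergodic component of $\mu$ carried by $S$. Propositions~\ref{root} and~\ref{graph} give a graph joining with $m_\tau(S)=1$.

Put $h(f)=f_2\tau(f_1)^{-1}$. Then $fm_\tau=(1,h(f))m_\tau$, and by dominated convergence
\begin{equation}\label{final}
\mu=\lim_j\E_{f\in F_j}(1,h(f))m_\tau.
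\end{equation}
The operators $h\mapsto f_2h\tau(f_1)^{-1}$ have $p$-power order, so they are unipotent. If $h(F)$ were unbounded, Lemmas~\ref{RM} and~\ref{HM}(a) would give $\mu\ge\eta_0m$, which is impossible. So $\mathcal C$ is compact. On its linear span $F$ acts through a relatively compact group, whose closure is transitive on $\mathcal C$. Hence $\rho$ exists and is unique, and \eqref{final} gives (ii).

If $F$ is $k$-split, it is an affine space, so each of its elements lies on a polynomial curve $f(t)$ in $F$ with $f(0)=1$. The entries of $h(f(t))$ are bounded, and they are polynomials in $t$ and $\sigma(t)$, where $\sigma$ is the field automorphism in $\tau$. Lemma~\ref{const}, applied to multiplication by a uniformizer, shows that they are constant. So $\mathcal C=\{1\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Sarith}]
Since an ergodic joining exists, $G_i$ is ergodic on the $i$-th space. So the quotient of that space by a compact open subgroup of $G_i'$ is $G_i$ modulo a lattice. Let $\pi_n$ be the product of the two quotient maps, for subgroups decreasing to $\{1\}$. If $\mu$ is not the product measure, then $\pi_n\mu$ is as in Theorem~\ref{joining}(ii) for all large $n$.

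Define $\mu_z$ by \eqref{iter} with $F$ in place of $H$. This construction commutes with factor maps. The measure $\pi_n\mu$ is a factor of the product of the profinite system $(\mathcal C,\rho)$ and the mixing system $m_\tau$. Hence its components $\pi_n\mu_z$ are the graph joinings $(1,h)m_\tau$. The graph associated with a graph joining is the commutator subgroup of its stabilizer, so for fixed $z$ it does not depend on $n$.

Thus $\mu_z$ is invariant and ergodic under a graph $\Delta$. It is carried by one orbit of $\Delta\times G_1'\times G_2'$, in which $\Delta$ is normal and unimodular. By \cite[Lemma 10.1]{MT}, an invariant ergodic measure for such a subgroup is homogeneous. If $F$ is $k$-split, then $\mathcal C=\{1\}$ for every $n$, so $\mu_z=\mu$.
\end{proof}

\section{Proof of Theorem~\ref{sharp}}\label{secsharp}

In the next lemma $u=u_i$ for either $i$, and $\om,\psi,d$ are attached to $u$.

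\begin{lem}\label{pmix}
For each nonempty $J\subset\Fp$ there is $C_J$ such that
$$\Bigl|\int\prod_{j\in J}f_j\circ u(jt)\,dm_i-\prod_{j\in J}\int f_j\,dm_i\Bigr|\le e^{-\ell}$$
whenever $\ell$ is large, $\log|t|\ge C_J\ell$, and the functions $|f_j|\le1$ have level $\ell$.
\end{lem}

\begin{proof}
We induct on $|J|$, the case $|J|=1$ being trivial. After a translation, $0\in J$. Pick $j_1\in J\setminus\{0\}$. Subtracting the mean of $f_{j_1}$ and using the inductive hypothesis at level $2\ell$, we reduce to showing that the integral is $O(e^{-2\ell})$ when $\int f_{j_1}=0$.

Translate the variable by $\psi(st^{-d})$ and average over $|s|\le e^{C_1\ell}$. By Lemma~\ref{lead} and the Cauchy--Schwarz inequality, the square of the integral is at most
$$\E_{s,s'}\int\prod_{j\ne0}\Bigl((f_j\circ\om(sj^d))\cdot(f_j\circ\om(s'j^d))\Bigr)\circ u(jt)\,dm_i.$$
The inductive hypothesis at a level $O(\ell)$, and \eqref{rootmix} for $f_{j_1}$, show that this is $O(e^{-4\ell})$.
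\end{proof}

We now match the two systems in Ornstein's $\bar d$-distance. Choose compact open sets $B_i\subset X_i$ with $|m_i(B_i)-1/2|<1/100$. Let $\Lambda^{(n)}$ be the span of $t_1,\dots,t_n$, and let $\beta_{i,n}$ be the law of the word $(1_{B_i}(u_i(t)x))_{t\in\Lambda^{(n)}}$ when $x$ has law $m_i$.

Let $C'$ be the larger of the two constants $C_{\Fp}$, and put $\ell_n=\log|t_{n+1}|/C'$, so that $\ell_n\ge C_*^{n+1}/C'$. If $C_*$ is large, the word above is a function of $x$ of level $\ell_n$. By Lemma~\ref{pmix}, $\beta_{i,n+1}$ is within
$$\epsilon_n=2^{p^{n+1}}e^{-\ell_n}$$
of $\beta_{i,n}^{\otimes p}$ in total variation. For large $C_*$ we have $\sum_{n\ge0}\epsilon_n<1/100$.

Let $d_n$ be the least expected proportion of differing letters, over all couplings of $\beta_{1,n}$ and $\beta_{2,n}$. Then $d_0\le1/50$. Taking $p$ independent copies of an optimal coupling gives $d_{n+1}\le d_n+2\epsilon_n$. So $d_n\le1/25$ for all $n$.

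Lift an optimal coupling to a joining on $X$, average it over $v(\Lambda^{(n)})$, and take a weak limit. We obtain a $V$-invariant joining that gives mass at most $1/25$ to the open set $\{(x,y):1_{B_1}(x)\ne1_{B_2}(y)\}$. This set has $m$-measure greater than $2/5$. So some ergodic component is a joining different from $m$, and Theorem~\ref{sharp} is proved.\qed

\end{document}
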